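\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\wt}{\widetilde}

\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator{\aff}{aff}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{On the complexity of the free space of a translating polytope in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $B$ be a fixed convex polytope that translates in $\R^d$, $d\ge 3$, among pairwise disjoint polyhedral obstacles of total complexity $n$. Its \emph{free space} $\F$ consists of the placements at which it penetrates no obstacle.

For $d=3$, Aronov and Sharir (1997) showed that $\F$ has complexity $O(n^2\log n)$, and Nivasch (2025) obtained the tight bound $O(n^2)$ when $B$ is a box.

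We determine the worst-case order of the complexity of $\F$ in every dimension, for every $B$ other than a point. It is $\Theta(n^{d-1})$ if $B$ is a belt polytope, a class that contains all boxes and zonotopes. For every other $B$ it is $\Theta(n^{d-1}\alpha(n))$, where $\alpha$ is the inverse Ackermann function. No general position is assumed. The main tool is a theorem on arbitrary unions of convex polytopes, which bounds the number of vertices in terms of the number of $(d-1)$-dimensional faces.

Keywords: motion planning, Minkowski sum, union complexity, lower envelope, belt polytope
\end{abstract}

\section{Introduction}\label{sec_intro}

In translational motion planning, a rigid robot $B\subset\R^d$ has to move among stationary obstacles while keeping its orientation. A placement of the robot is then a point of $\R^d$, and the collision-free placements form the \emph{free space} $\F$. When the robot and the obstacles are polyhedral, so is $\F$. The number of faces of all dimensions on its boundary, called its \emph{complexity}, governs the cost of the algorithms that construct it.

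We take $B$ to be a convex polytope of constant complexity, and we let $n$ be the total complexity of the obstacles. Each vertex of $\F$ is determined by at most $d$ contacts between the robot and the obstacles, which gives the trivial bound $O(n^d)$. The question is how much is gained from the convexity of the robot and the disjointness of the obstacles.

In the plane the answer is $\Theta(n)$, by Kedem, Livne, Pach, and Sharir \cite{KLPS}. In $\R^3$, Aronov and Sharir \cite{AS} proved an upper bound of $O(n^2\log n)$ for every convex polyhedral robot, and a lower bound of $\Omega(n^2\alpha(n))$ for some robots. Halperin and Yap \cite{HY} obtained $O(n^2\alpha(n))$ for a box and for a flat convex polygon; for polygons see also de Berg, Everett, and Guibas \cite{BEG}.

Recently, Nivasch \cite{N} removed the factor $\alpha(n)$ for a box in $\R^3$. He did the same for \emph{fully parallel} polygons, those in which each edge is parallel to another one, and he observed that the factor is needed for all other polygons. His proofs go through the possible triples of contacts, and reduce each of them to a question about envelopes of segments in a plane. For $d\ge4$ we know of no published tight bound, even for a box.

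\subsection{Our results}

A convex polytope $B$ is a \emph{belt polytope} if, for every edge $e$ of $B$, no line parallel to $e$ meets $B$ in exactly one point. Equivalently, the normal fan of $B$ is cut out by a hyperplane arrangement; equivalently, all two-dimensional faces of $B$ are fully parallel (see \cite[Theorem 2.3]{MS}; we use only the first description). Boxes, zonotopes, and fully parallel polygons are examples. Simplices of dimension at least $2$ and the octahedron are not belt polytopes.

Throughout, $d\ge3$ is fixed, and $B$ may have dimension smaller than $d$.

\begin{theorem}\label{thm_belt}
If $B$ is a box, or any other belt polytope, then its free space among polyhedral obstacles of total complexity $n$ in $\R^d$ has complexity $O(n^{d-1})$. The hidden constant depends on $d$ and $B$.
\end{theorem}

\begin{theorem}\label{thm_general}
For every convex polytope $B$, the free space of $B$ among polyhedral obstacles of total complexity $n$ in $\R^d$ has complexity $O(n^{d-1}\alpha(n))$. The hidden constant depends only on $d$ and on the number of vertices of $B$.
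\end{theorem}

Both bounds are attained, robot by robot.

\begin{theorem}\label{thm_lower}
If $B$ is not a point, then its free space can have $\Omega(n^{d-1})$ vertices. If $B$ is not a belt polytope, then its free space can have $\Omega(n^{d-1}\alpha(n))$ vertices.
\end{theorem}

Theorem \ref{thm_belt} contains both theorems of \cite{N}. The case $d=3$ of Theorem \ref{thm_general} answers the main open question posed there.

The upper bounds are proved in two independent steps. In Section \ref{sec_patches} we show that, for any union of convex polytopes of bounded complexity, it suffices to count the $(d-1)$-dimensional faces of the boundary. This step adapts the induction on \emph{popular faces} that Aronov, Pellegrini, and Sharir \cite{APS} and Aronov and Sharir \cite{AS94} developed from the proof of the zone theorem in \cite{ESS}. Those papers deal with hyperplanes and $(d-1)$-simplices, which have no thickness. For solid polytopes we replace popular faces by homology classes, which play a role similar to that of the special quadrilaterals and cubes of Aronov, Sharir, and Tagansky \cite{AST}. We stop the induction one step before the recurrence that would cost a logarithm.

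In Sections \ref{sec_general} and \ref{sec_belt} we count the $(d-1)$-dimensional faces. This is a topological problem, and we solve it by shrinking the robot. Topological estimates are also central to \cite{AS}, and counting free homothets of a polytope by means of envelopes is familiar from work on polyhedral Voronoi diagrams \cite{CKSTW,KS}. To remove $\alpha(n)$ for belt polytopes we use two ideas from \cite{N}: the contacts made by a fixed robot vertex do not cross one another, and a contact made by a robot edge can be cut into strips that no obstacle passes through.

\section{Preliminaries}\label{sec_prelim}

The obstacles are pairwise disjoint compact polyhedra in $\R^d$, each equal to the closure of its interior. Their boundaries are triangulated, and $n$ is the total number of simplices in these triangulations. We write $X-Y=\{x-y:x\in X,\ y\in Y\}$. A placement $x\in\R^d$ is \emph{free} if $x+B$ misses the interior of every obstacle.

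\paragraph{Contacts and faces.}
A \emph{contact} is a pair $(f,g)$, where $f$ is a face of $B$ (possibly $B$ itself) and $g$ is a boundary simplex. A placement $x$ \emph{realizes} the contact if $x\in\relint(g-f)$. The \emph{flat} and the \emph{codimension} of the contact are $\aff(g-f)$ and its codimension. A \emph{face} of $\F$ is a maximal connected set of free placements that realize the same nonempty set of contacts. The complexity of $\F$ is the number of its faces.

A \emph{corner} of a polyhedral set is a strict local minimum of some linear function on it. Every corner of $\F$ is a vertex, that is, a face consisting of one point.

\paragraph{Families of convex polytopes.}
A \emph{ridge} of a polytope is a face of codimension $2$. Let $\D$ be a family of $n$ convex $d$-polytopes in $\R^d$ of bounded complexity. Given a point $x$, take each member whose boundary contains $x$, and take its face that has $x$ in its relative interior. We call $\D$ \emph{transversal} if, for every $x$, the normal spaces of these faces are linearly independent. In suitable affine coordinates near $x$, each of these members is then a convex cone defined by its own group of coordinates.

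The point $x$ is a \emph{vertex} of $\D$ if the codimensions of these faces add up to $d$. A vertex is \emph{outer} if it lies on a ridge of some member, and \emph{inner} otherwise. An inner vertex lies on facets of exactly $d$ members. An outer vertex is determined by at most $d-1$ members, so there are only $O(n^{d-1})$ outer vertices.

Put $\F(\D)=\R^d\setminus\bigcup_{D\in\D}\interior D$. Its vertices are the vertices of $\D$ that it contains. A \emph{patch} of $\F(\D)$ is a connected component of $G\cap\F(\D)$, where $G$ is a facet of a member of $\D$.

\paragraph{General position.}
Most of the paper concerns obstacles that are pairwise disjoint $d$-simplices $C_1,\dots,C_n$. Define
\[
D_i=C_i-B,\qquad \wt D_i=\{(x,\mu)\in\R^{d+1}: 0\le\mu\le2,\ x\in C_i-\mu B\}.
\]
These are convex polytopes of bounded complexity, and $\F=\F(\{D_1,\dots,D_n\})$. Each face of $D_i$ is uniquely of the form $g-f$, for faces $g$ of $C_i$ and $f$ of $B$. We say that the simplices are in \emph{general position} if:
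\begin{itemize}
\item every facet $g-f$ of every $D_i$ has $\dim g+\dim f=d-1$;
\item the family of the $D_i$ is transversal;
\item the family of the $\wt D_i$ is transversal at all points with $0<\mu<2$.
\end{itemize}
The first condition holds for generic simplices. The other two hold after a generic translation of each simplex, because faces with linearly dependent normal spaces can meet only if the translations satisfy a nontrivial affine equation.

The following lemma is proved in Section \ref{sec_genpos}.

\begin{lemma}\label{lem_genpos}
Suppose that the free space of $B$ among any $n$ disjoint $d$-simplices in general position has at most $V(n)$ vertices. Then the free space of $B$ among arbitrary obstacles of total complexity $n$ has complexity $O(V(n)+n^{d-1})$.
\end{lemma}

\section{Envelopes and sweeps}\label{sec_tools}

We use the following result of Hart and Sharir \cite{HS} (for $m=2$) and of Pach and Sharir \cite{PS} and Edelsbrunner \cite{E} (for $m\ge3$). The case $m=1$ is trivial.

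\begin{theorem}\label{thm_env}
For fixed $m\ge1$, the lower envelope of $n$ nonvertical $(m-1)$-simplices in $\R^m$ has $O(n^{m-1}\alpha(n))$ faces of all dimensions.
\end{theorem}

Wiernik and Sharir \cite{WS} showed that this is tight for segments in the plane. The factor $\alpha(n)$ is not needed if we only want to cut the visible region into convex pieces.

\begin{lemma}\label{lem_prism}
Let $P,K_1,\dots,K_n$ be convex polytopes of bounded complexity, with $\dim P=m\ge1$, and let $u$ be a direction parallel to $P$. Suppose that for every $i$ and every line $\ell$ parallel to $u$, the set $K_i\cap P\cap\ell$ is empty or contains an endpoint of $P\cap\ell$. Then there are $O(n^{m-1})$ open prisms parallel to $u$, whose union is dense in $\aff P$, such that within each prism:
\begin{enumerate}
\item each of $P$ and $P\cap K_i$ is empty or is the region between two affine graphs;
\item the set $\relint P\setminus\bigcup K_i$ is convex.
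\end{enumerate}
\end{lemma}

\begin{proof}
Project $\aff P$ along $u$ onto $\R^{m-1}$. Choose $O(n)$ hyperplanes that cover all the projections of faces of $P$ and of the $P\cap K_i$ that are not full-dimensional. The preimages of the open cells of this arrangement are prisms that satisfy (1). If $K_i$ contains the upper endpoint of $P\cap\ell$ for one line $\ell$ in a prism, then by (1) it does so for all of them. The same holds for lower endpoints. Hence the set in (2) is defined by strict linear inequalities.
\end{proof}

Next, let $Y=P\setminus\bigcup\interior K_i$. Here $P$ and the $K_i$ are convex polytopes of bounded complexity, the $K_i$ are full-dimensional, and each point of $P$ is on the boundary of $O(1)$ of the $K_i$. A point $v\in Y$ is a \emph{vertex} of $Y$ if the affine hulls of the faces of $P$ and of the $K_i$ that contain $v$ have no other common point. A vertex is \emph{reflex} if it lies on a ridge of some $K_i$. Given a generic linear function $z$, the \emph{lower cone} at $v$ consists of the vectors $w$ such that $z(w)<0$ and $v+\varepsilon w\in Y$ for all small $\varepsilon>0$.

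\begin{lemma}\label{lem_sweep}
Let $Z$ be a component of $Y$ with $r$ reflex vertices.
\begin{enumerate}
\item If $r=0$, then $Z$ is convex.
\item The function $z$ has at most $1+O(r')$ local minima on $Z$, where $r'\le r$ is the number of vertices of $Z$ with a disconnected lower cone.
\item For every face $\Phi$ of $P$, the sum of the Betti numbers of $Z\cap\Phi$ is $O(1+r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Z$ meets a ridge of some $K_i$, then the lowest point of the intersection is a reflex vertex. So if $r=0$, then $Z$ is closed, connected, and locally convex, and hence convex.

Now sweep $Z$ by the sublevel sets of $z$. By piecewise-linear Morse theory, their homotopy type changes only at vertices, and passing a vertex attaches a cone over a complex that is homotopy equivalent to the lower cone. An empty lower cone means a local minimum, and starts a new component. Nothing else happens at a vertex that is not reflex, since its lower cone is convex. At a reflex vertex the Betti numbers change by $O(1)$, and components can merge only if the lower cone is disconnected. This proves (2).

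The same sweep of $Z\cap\Phi$ bounds its higher Betti numbers by $O(r)$. To count its components, take $z=z_\Phi+\varepsilon z_0$, where $z_\Phi$ attains its minimum over $P$ exactly on $\Phi$, the function $z_0$ is generic, and $\varepsilon>0$ is small. The lowest point of each component of $Z\cap\Phi$ is then a local minimum of $z$ on $Z$, so (2) applies.
\end{proof}

\section{Patches bound the number of vertices}\label{sec_patches}

The result of this section does not involve Minkowski sums.

\begin{theorem}\label{thm_patches}
Let $\D$ be a transversal family of $n$ convex $d$-polytopes of bounded complexity in $\R^d$, and let $\varphi\ge1$ be nondecreasing. Suppose that $\F(\D')$ has at most $r^{d-1}\varphi(r)$ patches for every subfamily $\D'\subseteq\D$ of every size $r$. Then $\F(\D)$ has $O(n^{d-1}\varphi(n))$ vertices.
\end{theorem}

For $d=3$ this is essentially Euler's formula. In higher dimensions a convex polytope can have many more vertices than facets, and the hypothesis on subfamilies becomes important.

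We use Borel--Moore homology with coefficients in $\mathbb F_2$. Thus, if $X=P\setminus Q$ for compact polyhedra $Q\subseteq P$, then $H_i(X)$ is the relative group $H_i(P,Q)$, which depends only on $X$. It is additive over components, and the compact components of $X$ form a basis of $H_0(X)$. The space $\R^a\times[0,\infty)^b$ has no homology if $b>0$, and has homology only in degree $a$ if $b=0$. A closed subset $X'\subseteq X$ gives an exact sequence
\begin{equation}\label{eq_les}
\cdots\to H_{i+1}(X\setminus X')\to H_i(X')\to H_i(X)\to H_i(X\setminus X')\to H_{i-1}(X')\to\cdots,
\end{equation}
which is natural under inclusions of closed subsets and restrictions to open subsets.

\subsection{Cells that are cut by several polytopes}

Write $\F=\F(\D)$, and fix a generic linear function $z$. A \emph{frame} is a set $A$ of facets of distinct members of $\D$, and $\Lambda_A$ denotes their intersection, with $\Lambda_\emptyset=\R^d$. Let $A$ be a nonempty frame, and let $J$ be a set of $k$ members of $\D$ that have no facet in $A$. For a compact polyhedron $P$ put $P^J=P\cap\bigcap_{D\in J}\interior D$. Define
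\[
Y(A,J)=\Big(\Lambda_A\cap\bigcap_{D\in J}D\Big)\setminus\bigcup_{D\notin J}\interior D,
\qquad
b(A,J)=\dim H_k\big(Y(A,J)^J\big).
\]
For $J=\emptyset$, this is the number of components of $\F\cap\Lambda_A$. In general, a typical contribution to $b(A,J)$ comes from a free cell of $\D\setminus J$ within $\Lambda_A$ that the members of $J$ cut into $2^k$ pieces, as $k$ independent slabs would. We will track the quantities
\[
N_t^k(\D)=\sum_{|J|=k,\ |A|=d-k-t}b(A,J),\qquad t\in\{1,2\},\quad 0\le k\le d-1-t.
\]

Let $Z$ be a component of $Y(A,J)$, and suppose it contains $\rho$ outer vertices. Apply Lemma \ref{lem_sweep} with $P=\Lambda_A\cap\bigcap_{D\in J}D$; all reflex vertices are outer. The set $Z^J$ is obtained from $Z$ by removing $O(1)$ faces of $P$. So part (3) of that lemma and the Mayer--Vietoris sequence give $\dim H_k(Z^J)=O(1+\rho)$.

If $\rho=0$, then $Z$ meets no ridge of any member of $\D$, and it is a simple convex polytope of dimension $d-|A|$. We call $Z$ \emph{essential} if $\rho=0$ and $H_k(Z^J)\ne0$.

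A given point lies in $Y(A,J)$ for only $O(1)$ pairs $(A,J)$ with $|J|\le d$. Indeed, $A$ consists of facets through the point, and $J$ consists of members that contain the point and includes all those that contain it in their interior. Since there are $O(n^{d-1})$ outer vertices, we obtain
\begin{equation}\label{eq_ess}
N_t^k(\D)=O\big(\text{number of essential components occurring in the sum}+n^{d-1}\big).
\end{equation}

Write $J=\{X_1,\dots,X_k\}$, following a fixed order on $\D$. A \emph{selection} is a frame $\sigma=\{G_1,\dots,G_k\}$ in which $G_i$ is a facet of $X_i$. For a compact polyhedron $P$, let
\[
P_i=P\cap\relint G_1\cap\dots\cap\relint G_i\cap\interior X_{i+1}\cap\dots\cap\interior X_k .
\]
Then $P_0=P^J$, and $P_i$ is closed in $P_{i-1}\cup P_i$. Composing the $k$ connecting maps of \eqref{eq_les} gives a linear map
\[
\delta_\sigma\colon H_k(P^J)\to H_0(P_k),
\]
which commutes with inclusions $P\subseteq P'$.

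\begin{lemma}\label{lem_ess}
Let $Z$ be an essential component of $Y(A,J)$.
\begin{enumerate}
\item There are a selection $\sigma$ and a class $c\in H_k(Z^J)$ such that $\delta_\sigma(c)\ne0$.
\item Some vertex of $Z$ lies on the boundary of every member of $J$ and is a local minimum of $z$ on $\F\cap\Lambda_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $Z$ be any convex polytope that lies in all members of $J$ and misses their ridges. We show by induction on $k$ that $H_i(Z^J)=0$ for $i>k$, and that the maps $\delta_\sigma$ have no common kernel. This is clear for $k=0$. For $k>0$, put $J'=J\setminus\{X_1\}$. The sets $Z\cap G$, for the facets $G$ of $X_1$, are convex and pairwise disjoint. Hence \eqref{eq_les} gives an exact sequence
\[
H_i(Z^{J'})\to H_i(Z^J)\to\bigoplus_G H_{i-1}\big((Z\cap G)^{J'}\big).
\]
By induction the left group vanishes for $i\ge k$, so the second map is injective. Both claims follow by applying the induction hypothesis to the polytopes $Z\cap G$.

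For (2), consider the faces of $Z$ that are not contained in the boundary of any member of $J$. Their relative interiors partition $Z^J$. For a vertex $v$, let $Z_v$ be the union of those relative interiors whose face has $v$ as its highest vertex. Adding the sets $Z_v$ from the lowest $v$ upward gives a filtration of $Z^J$ by closed subsets. By \eqref{eq_les}, $H_k(Z_v)\ne0$ for some $v$.

As $Z$ is simple, the faces whose highest vertex is $v$ correspond to the sets of descending edges at $v$. Suppose that $v$ lies on $a$ facets of members of $J$. Each of these facets is left by exactly one edge at $v$. The set $Z_v$ is empty unless all these $a$ edges descend. If they do, then $Z_v\cong\R^a\times[0,\infty)^b$, where $b$ is the number of other descending edges. Therefore $a=k$ and $b=0$.

In particular $v\in\F$. Near $v$, the set $\F\cap\Lambda_A$ is the orthant obtained from that of $Z$ by reversing the $k$ descending edges. All its edges ascend.
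\end{proof}

\subsection{Three inequalities}

\begin{lemma}\label{lem_top}
If $\F$ has $p$ patches, then $N_1^{d-2}(\D)=O(p+n^{d-1})$.
\end{lemma}

\begin{proof}
Here $A$ consists of a single facet $G$. By Lemma \ref{lem_ess}(2), each essential component can be charged to a local minimum of $z$ on $\F\cap G$, and each such point is charged $O(1)$ times. By Lemma \ref{lem_sweep}(2), there are $O(p+n^{d-1})$ such local minima over all $G$. Now use \eqref{eq_ess}.
\end{proof}

\begin{lemma}\label{lem_euler}
For $0\le k\le d-3$ we have $N_1^k(\D)=O(N_2^k(\D)+n^{d-1})$.
\end{lemma}

\begin{proof}
Let $Z$ be an essential component of $Y(A,J)$, where $|J|=k$ and $|A|=d-k-1\ge2$. Choose $\sigma$ and $c$ as in Lemma \ref{lem_ess}(1). Then $E=Z\cap\Lambda_\sigma$ is a segment, it is a component of $\F\cap\Lambda_{A\cup\sigma}$, and $\delta_\sigma(c)=[E]$. Choose two facets of $A$, and let $S$ consist of the other $d-3$ facets in $A\cup\sigma$. We say that $E$ is \emph{marked} for the pair $(S,J)$. Since $E$ and $J$ determine $Z$, by \eqref{eq_ess} it suffices to count marked edges.

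Fix $(S,J)$, which also fixes $\sigma$. Let $M=\F\cap\Lambda_S$, and let $\rho$ be the number of outer vertices in $M$. By transversality, $M$ is a three-dimensional polyhedral manifold with boundary. A marked edge lies on two facets outside $S$. For each such facet $G$, it lies in one component of $M\cap G$; we call this polygon \emph{marked} as well. Let $w$ be the number of marked polygons.

\emph{There are $O(w+\rho)$ marked edges.} The nonconvex vertices of the marked polygons are outer vertices. So we can cut these polygons into $O(w+\rho)$ convex pieces. On each marked edge choose a point that is not a vertex of a piece, and join through it the centers of the two pieces that contain it. This draws a graph on the closed surface $\partial M$ without crossings. The graph is simple: two convex pieces meet in a convex set, so they cannot share points of two different marked edges.

A simple graph with $\nu$ nodes, embedded in a closed connected surface of Euler characteristic $\chi$, has at most $3\nu+3\max(0,-\chi)$ edges. The angle defect of $\partial M$ is positive at each inner vertex, which is a convex trihedral corner, and it is at least $-O(1)$ at each outer vertex. By the Gauss--Bonnet formula, the terms $\max(0,-\chi)$ of the components of $\partial M$ add up to $O(\rho)$. This proves the claim.

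\emph{Counting the marked polygons.} Only $O(\rho)$ of them contain an outer vertex. Let $W\subseteq G$ be one that does not, and let $E\subset W$ be a marked edge, arising from $Z$ and $c$. Put $A'=(S\setminus\sigma)\cup\{G\}$ and $P=Y(A',J)$. Then $|A'|=d-k-2$ and $Z\subseteq P$. Since $W$ misses all ridges, it is a compact component of $P_k$. By naturality, $\delta_\sigma$ maps the image of $c$ in $H_k(P^J)$ to $[W]$. Distinct polygons $W\subseteq G$ give linearly independent classes $[W]$, so there are at most $b(A',J)$ of them.

Finally, sum over $(S,J)$. Each pair $(A',J)$ arises from $O(1)$ choices of $S$ and $G$, and each outer vertex lies in $M$ for $O(1)$ pairs $(S,J)$.
\end{proof}

\begin{lemma}\label{lem_rec}
For $0\le k\le d-3$ we have
\[
(n-d+2)\,N_2^k(\D)\le\sum_{X\in\D}N_2^k(\D\setminus\{X\})+(k+1)\,N_1^{k+1}(\D).
\]
\end{lemma}

\begin{proof}
Let $|J|=k$ and $|A|=d-k-2$. Let $X$ be one of the $n-d+2$ members that neither belong to $J$ nor have a facet in $A$. Denote by $Y_{-X}$ and $b_{-X}$ the objects defined for $\D\setminus\{X\}$. The set $Y(A,J)^J$ is closed in $Y_{-X}(A,J)^J$, and its complement is $Y(A,J\cup\{X\})^{J\cup\{X\}}$. So \eqref{eq_les} gives
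\[
b(A,J)\le b_{-X}(A,J)+b(A,J\cup\{X\}).
\]
Sum this over $A$, $J$, and $X$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_patches}}

Let $N_t^k(r)$ be the maximum of $N_t^k$ over the subfamilies of size $r$. We prove that $N_1^k(r)=O(r^{d-1}\varphi(r))$ by descending induction on $k$. The case $k=d-2$ is Lemma \ref{lem_top}.

Assume the bound for $k+1$. Apply Lemma \ref{lem_rec} to the subfamilies of size $r\ge d-1$, and divide by $(r-d+2)\binom r{d-2}=r\binom{r-1}{d-2}$. This gives
\[
\frac{N_2^k(r)}{\binom r{d-2}}\le\frac{N_2^k(r-1)}{\binom{r-1}{d-2}}+O(\varphi(r)).
\]
Since $N_2^k(d-2)=O(1)$ and $\varphi$ is nondecreasing, we get $N_2^k(r)=O(r^{d-1}\varphi(r))$. Lemma \ref{lem_euler} completes the induction step.

Every inner vertex of $\F$ is an endpoint of one of the $N_1^0(\D)$ components of the sets $\F\cap\Lambda_A$ with $|A|=d-1$. The outer vertices number $O(n^{d-1})$. \qed

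\section{The case of a general convex robot}\label{sec_general}

Let $C_1,\dots,C_n$ be disjoint $d$-simplices in general position. Every subfamily is again in general position. By Theorem \ref{thm_patches} and Lemma \ref{lem_genpos}, Theorem \ref{thm_general} will follow once we show that $\F$ has $O(n^{d-1}\alpha(n))$ patches.

Choose $\mu_0\in(0,1)$ so small that the sets $C_i-\mu_0B$ are pairwise disjoint, and let
\[
U=\big(\R^d\times[\mu_0,1]\big)\setminus\bigcup_i\interior\wt D_i .
\]
A point $(x,\mu)\in U$ is a free placement of the scaled robot $\mu B$, and the slice $\mu=1$ of $U$ is $\F$. For a proper face $\Phi=g-f$ of $D_i$, let
\[
\wt\Phi=\{(x,\mu):\mu_0\le\mu\le1,\ x\in g-\mu f\}.
\]
For $p\in B$, put $u_p=(-p,1)$. Moving in direction $u_p$ enlarges the robot about its point $p$. Since $B$ is convex, we have the following two facts.
\begin{itemize}
\item Up to the level $\mu=1$, a motion in direction $u_p$ never leaves $\wt D_i$, nor its interior. If $p\in f$, it never leaves $\wt\Phi$ either.
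\item For a facet $G=g-f$, the set $\wt G$ is parallel to $u_p$ if and only if $p\in f$.
\end{itemize}

Vertices of $U$ are defined as in Section \ref{sec_tools}, with the hyperplanes $\mu=\mu_0$ and $\mu=1$ included among the faces. A vertex of $U$ is \emph{special} if it lies on $\wt R$ for a ridge $R$ of some $D_i$. It is \emph{minor} if it lies on the boundaries of at most $d-1$ of the $\wt D_i$. There are $O(n^{d-1})$ minor vertices. By general position, a special vertex that is not minor has $\mu_0<\mu<1$, lies in the relative interior of one $\wt R$, and lies in the relative interiors of facets of exactly $d-1$ other polytopes.

\begin{lemma}\label{lem_special}
The set $U$ has $O(n^{d-1}\alpha(n))$ special vertices.
\end{lemma}

\begin{proof}
Fix a ridge $R=g-f$ and a point $p\in f$, and regard $u_p$ as the upward vertical direction in the $(d-1)$-flat $\aff\wt R$. Let $v\in\wt R$ be a vertex that is not minor. Suppose that $s$ of its other $d-1$ facets are vertical; then $s\le d-2$. Fix these facets, in one of $O(n^s)$ ways. They cut out a vertical flat $\Pi\subseteq\aff\wt R$ of dimension $m=d-1-s$, in which the remaining $m$ facets cross at $v$.

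Discard the $s+1$ polytopes that define $\Pi$. None of the other $\wt D_i$ has a point directly below $v$ with $\mu\ge\mu_0$. Indeed, such a polytope would contain $v$, so it would be one of the $m$ polytopes that have $v$ on a nonvertical facet; but then $v$ is its lowest point on that line. Therefore $v$ is a vertex of the lower envelope in $\Pi$ of the nonvertical sets $\wt G\cap\Pi$, where $G$ ranges over the facets of the polytopes not discarded. These sets can be triangulated into $O(n)$ simplices, so Theorem \ref{thm_env} allows $O(n^{m-1}\alpha(n))$ such vertices.

This gives $O(n^{d-2}\alpha(n))$ vertices for each of the $O(n)$ ridges.
\end{proof}

Now let $G=g-f$ be a facet of $D_a$, and put $Y_G=\wt G\cap U$. The patches on $G$ are the components of the slice $\mu=1$ of $Y_G$. Take $p\in f$, and move any point of $Y_G$ in direction $-u_p$. It stays in $Y_G$ until it reaches the relative boundary of $\wt G$. This shows that
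\begin{equation}\label{eq_comp}
\text{every component of $Y_G$ meets the level $\mu=\mu_0$ or meets $\wt R$ for a ridge $R\subset G$ of $D_a$.}
\end{equation}
The slice $\mu=\mu_0$ of $Y_G$ is convex, by the choice of $\mu_0$. So all but one of the components of $Y_G$ meet some $\wt R$, and each of these contains a special vertex.

Apply Lemma \ref{lem_sweep}(3) to each component, with $P=\wt G$ and with $\Phi$ the face $\mu=1$. All reflex vertices are special. Hence the number of patches on $G$ is $O(1+s_G)$, where $s_G$ is the number of special vertices on $\wt G$. Each vertex lies on $O(1)$ of the sets $\wt G$. By Lemma \ref{lem_special}, there are $O(n^{d-1}\alpha(n))$ patches in all, and Theorem \ref{thm_general} follows.

\section{The case of a belt polytope}\label{sec_belt}

We keep the notation of the previous section. To prove Theorem \ref{thm_belt}, it suffices to show that $\F$ has $O(n^{d-1})$ patches when $B$ is a belt polytope. We treat the facets $g-f$ with $\dim f\ge1$ and those with $\dim f=0$ separately.

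\begin{lemma}\label{lem_nonvertex}
If $B$ is a belt polytope, then each facet $G=g-f$ with $\dim f\ge1$ carries $O(n^{d-2})$ patches.
\end{lemma}

\begin{proof}
Let $e$ be an edge of $f$. The length of the chords of $B$ parallel to $e$ is a positive concave piecewise-linear function on the projection of $B$ along $e$. So it is at least some $\delta=\delta(B)>0$. Each $D_i$ is a union of translates of $-B$, so its chords parallel to $e$ also have length at least $\delta$.

By general position, $G$ is affinely the product of $g$ and $-f$. Cut $f$ into $O(1)$ convex pieces whose chords parallel to $e$ have length at most $\delta$, and cut $G$ accordingly. If a chord of $D_i$ meets a collinear chord of such a piece, then it contains one of its endpoints. So Lemma \ref{lem_prism} applies to each piece, with $m=d-1$ and with the polytopes $D_i$ other than the one that has $G$ as a facet. By transversality, every patch on $G$ contains one of the resulting $O(n^{d-2})$ nonempty convex sets.
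\end{proof}

The next lemma holds for every convex polytope $B$. It is the $d$-dimensional counterpart of the bound on triple vertex contacts in \cite{N}.

\begin{lemma}\label{lem_vertex}
Let $q$ be a vertex of $B$. The facets of the form $g-q$ carry $O(n^{d-1})$ patches in total.
\end{lemma}

\begin{proof}
Say that these facets have \emph{type $q$}. Let $z=-\mu+\varepsilon z_0$, with $z_0$ generic and $\varepsilon>0$ small. Each patch on a facet $G$ contains a local minimum of $z$ on $Y_G$. By Lemma \ref{lem_sweep}(2), it suffices to count the components of the sets $Y_G$ and their vertices with a disconnected lower cone.

For a ridge $R=g_R-f_R$ of $D_j$, choose $p\in\relint f_R$ and regard $u_p$ as vertical. Each $\wt D_i$ with $i\ne j$ meets each vertical chord of $\wt R$ in the empty set or in an upper segment. So Lemma \ref{lem_prism} gives $O(n^{d-2})$ prisms for $\wt R$. By transversality, $\relint\wt R\setminus\bigcup_{i\ne j}\wt D_i$ is dense in $\wt R\cap U$. Hence $\wt R\cap U$ has $O(n^{d-2})$ components. By \eqref{eq_comp}, the sets $Y_G$ have $O(n^{d-1})$ components altogether.

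Let $G$ be a facet of $D_a$ of type $q$, and let $v$ be a vertex of $Y_G$ with a disconnected lower cone. We may assume that $v$ is not minor. Since $v$ is reflex, it lies in the relative interior of $\wt R$ for a ridge $R$ of some $D_j$ with $j\ne a$. Near $v$, the set $Y_G$ is the product of the complement of a planar wedge and the $(d-2)$-dimensional orthant $\wt G\cap\wt R\cap U$. If this orthant contained a descending vector, the lower cone would be star-shaped with respect to that vector. So $v$ is a local minimum of $z$ on $\wt G\cap\wt R\cap U$. It remains to show that, for fixed $R$, there are $O(n^{d-2})$ such local minima over all $G$ of type $q$.

Every $(x,\mu)\in\wt G$ satisfies $x+\mu q\in C_a$. Since the obstacles are disjoint, this has two consequences. First, the sets $\wt G$ of type $q$ that belong to different obstacles are disjoint. Second, $f_R\ne\{q\}$, for otherwise the point $v=(x,\mu)$ would also satisfy $x+\mu q\in C_j$. Hence $p\ne q$, and the sets $\wt G$ of type $q$ are not vertical.

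Consider one of the prisms of $\wt R$. Within it, each nonempty $\wt D_i\cap\wt R$ with $i\ne j$ is the part of $\wt R$ above an affine graph. The graphs that lie on facets of type $q$ are pairwise disjoint. So all of them except the lowest are contained in the polytope of the lowest one. The part of the lowest one that lies strictly below all the other graphs is convex.

By transversality, these convex sets, at most one per prism, are dense in the union of the sets $\wt G\cap\wt R\cap U$ of type $q$. The closure of each of them lies in one $\wt G\cap\wt R\cap U$ and, being convex, contains at most one of its local minima. This gives the bound $O(n^{d-2})$.
\end{proof}

Lemmas \ref{lem_nonvertex} and \ref{lem_vertex}, together with Theorem \ref{thm_patches} and Lemma \ref{lem_genpos}, prove Theorem \ref{thm_belt}.

\section{Lower bounds}\label{sec_lower}

In this section we prove Theorem \ref{thm_lower}. The problem is invariant under affine transformations, which we use freely. Both constructions consist of $O(m)$ convex obstacles of bounded complexity. We describe them as flat \emph{plates}, to be thickened slightly in all directions.

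\subsection{A robot that is not a point}

Choose a linear function with a unique minimum and a unique maximum on $B$. Choose coordinates in which these two vertices are $0$ and $(0,\dots,0,1)$ and the function is $x_d$. Compress the other coordinates until $|x_i|\le1/4$ on $B$ for all $i<d$.

Pick distinct heights $h_1,\dots,h_{d-1}\in(1/3,2/3)$. For each $i<d$ and each $a\in\{0,\dots,m\}$, place the plate
\[
\{y\in[0,m]^{d-1}:y_i=a\}\times\{h_i\}.
\]
Add the two plates $[0,m]^{d-1}\times\{-1/4\}$ and $[0,m]^{d-1}\times\{5/4\}$. For each of the $m^{d-1}$ unit grid cubes $Q\subset[0,m]^{d-1}$, the center of $Q\times[-1/4,1/4]$ is free, and no point of its boundary is free. So $\F$ has at least $m^{d-1}$ bounded components, and each of them has a corner.

\subsection{A robot that is not a belt polytope}

This construction extends the three-dimensional one of \cite{AS,N}. Write points as $(y,t)\in\R^{d-1}\times\R$. We may assume that $e=\{0\}\times[0,1]$ is an edge of $B$, and that some vertical line meets $B$ in a single point. The length of the vertical chords is concave, so it vanishes at a vertex of the vertical projection of $B$. Hence there is a vertex $q=(y_q,t_q)$ of $B$, with $y_q\ne0$, that is the only point of $B$ on its vertical line.

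Near the segment $\{0\}\times[1/5,4/5]$, the robot coincides with $T\times\R$ for a pointed cone $T\subset\R^{d-1}$. Write $y=(s,y_1,\dots,y_{d-3},w)$. By a linear change of the coordinates $y$, we can make $T$ as narrow as we like around the positive $w$-axis.

\paragraph{A terrain in $\R^{d-1}$.}
By \cite{WS}, there are $m$ segments in the square $(0,1)^2$ of the $(s,w)$-plane whose upper envelope has $\Omega(m\alpha(m))$ crossing points. Ignore the $O(m)$ crossings that lie on a vertical line through a segment endpoint. For each segment, take the product of $[0,m]^{d-3}$ with the trapezoid between the segment and the line $w=0$. For each $j\le d-3$ and each $a\in\{0,\dots,m-1\}$, take the ramp
\[
\{0\le s\le1,\ \ (y_1,\dots,y_{d-3})\in[0,m]^{d-3},\ \ a\le y_j\le a+1/2,\ \ 0\le w\le2(y_j-a)\}.
\]
Call all these polytopes $K_1,K_2,\dots$.

Choose a crossing $(s_0,w_0)$ and one ramp $a_j$ for each $j$, and put $y_j=a_j+w_0/2$. The resulting point lies in the relative interiors of top facets whose normals span $\R^{d-1}$, and it is neither in nor below any other $K_i$. So, if $T$ is narrow enough, it is a corner of
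\[
W=\R^{d-1}\setminus\bigcup_i\interior(K_i-T).
\]
Thus $W$ has $\Omega(m^{d-2}\alpha(m))$ corners. As $T$ is a cone, we may scale the $K_i$ so that they and these corners lie in $(-\eta,\eta)^{d-1}$, for any $\eta>0$.

\paragraph{The obstacles.}
Place the plates $K_i\times\{h_i\}$ at distinct heights $h_i\in(1/2,3/4)$, thickened only in the $t$-direction. If $\eta$ is small, then a placement in $[-\eta,\eta]^{d-1}\times[0,1/4]$ is free with respect to them exactly when $y\in W$.

Next, for $a=0,\dots,m$, place the plate $\big(y_q+[-2\eta,2\eta]^{d-1}\big)\times\{t_q+a/(4m)\}$. For $y\in[-\eta,\eta]^{d-1}$, this plate blocks the placement $(y,a/(4m))$. The part of $B$ above a shrinking neighborhood of $y_q$ shrinks to $q$. So, for small $\eta$, the plate blocks $(y,t)$ only if $|t-a/(4m)|<1/(12m)$. For small $\eta$ the plates are also pairwise disjoint.

Above each corner of $W$ we now have $m$ free vertical intervals. Near the lower endpoint of such an interval, $\F=\{(y,t):y\in W,\ t\ge\tau(y)\}$ for a Lipschitz function $\tau$. If $\zeta$ is a linear function that has a strict local minimum at the corner of $W$, then $\lambda\zeta(y)+t$ has one at this endpoint, for large $\lambda$. Hence $\F$ has $\Omega(m^{d-1}\alpha(m))$ corners. This completes the proof of Theorem \ref{thm_lower}.

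\section{On the general position assumption}\label{sec_genpos}

We now prove Lemma \ref{lem_genpos}. As in \cite{AS,N}, we perturb the obstacles so that the free space only grows, and we count separately the faces that might be lost.

\paragraph{Local structure.}
Let $x$ be free, and let $L$ be the intersection of the flats of its contacts. Near $x$, the placements that realize the same contacts as $x$ are exactly those in $L$. All of them are free. Indeed, near a point where $x+f$ touches $g$, the obstacle is invariant under small translations parallel to $g$, and the robot under those parallel to $f$.

Let $\mathcal A$ be an arrangement of $O(n)$ hyperplanes in which each polytope $g-f$ is a union of relatively open cells. It follows that each face of $\F$ is a relatively open subset of its flat $L$, and a union of cells of $\mathcal A$. An arrangement of $O(n)$ hyperplanes in $\R^i$ has $O(n^i)$ cells, and only $O(n^{i-1})$ of its $i$-cells touch a given hyperplane.

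\paragraph{Passing to simplices.}
Choose a sample point in each cell of $\mathcal A$. Shrink each boundary simplex $g$ about its centroid to a simplex $g^\circ\subset\relint g$. Shrink it so little that every sample point in $\relint(g-f)$ is also in $\relint(g^\circ-f)$. Extend $g^\circ$ to a thin $d$-simplex $\tau_g$ that has $g^\circ$ as a face and otherwise lies in the interior of the obstacle. These $n$ simplices can be taken pairwise disjoint, and their free space contains $\F$.

Suppose that a free sample point $x$ realizes $(f,g)$. Then $x$ is on the boundary of $\tau_g-B$, so the contact has positive codimension. If the codimension is $1$, then near $x$ the set $\tau_g-B$ is a halfspace bounded by the flat of the contact. We call the opposite closed halfspace the \emph{free side} of the contact.

\paragraph{Irregular faces.}
Let $\Phi$ be a $j$-dimensional face of $\F$ with flat $L$. Let $v$ be the lowest point of its closure with respect to a generic linear function $z$; it is a vertex of $\mathcal A$. We show that each of the following cases accounts for $O(n^{d-1})$ faces.

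\emph{Case 1: $\Phi$ has a contact of codimension at least $2$.} Then $L$ is determined by at most $d-j-1$ contacts, and $L$ contains $O(n^j)$ cells.

From now on, all contacts of $\Phi$ have codimension $1$. So $L$ is determined by $d-j$ of them, and any one of them can be included among these.

\emph{Case 2: some contact of $\Phi$ is not realized at $v$.} Then $v$ lies in one of $O(1)$ hyperplanes of $L$ that are determined by this contact. There are $O(n^{d-j})$ choices for $L$ and the contact, and $O(n^{j-1})$ choices for a $j$-cell of $L$ that touches the hyperplane.

From now on, all contacts of $\Phi$ are realized at $v$. Let $\Gamma$ be the intersection of $L$ with the free sides of all codimension-$1$ contacts of $v$. This is a convex cone with apex $v$, and it contains $\Phi$ near $v$.

\emph{Case 3: some $j$-cell in $\Gamma$ that touches $v$ is not contained in $\Phi$.} Then some $(j-1)$-cell $E\subset\relint\Gamma$ that touches $v$ separates a $j$-cell of $\Phi$ from a $j$-cell of $L$ outside $\Phi$. The cell $E$ is free and realizes all the contacts of $\Phi$. So it also realizes another contact $O$, whose flat meets $L$ exactly in $\aff E$.

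Suppose that $O$ has codimension $1$. Its flat passes through $\relint\Gamma$, so $O$ is not realized at $v$. Hence $j\ge2$, and $E$ touches one of $O(1)$ hyperplanes of $\aff E$ that are determined by $O$. There are $O(n^{d-j}\cdot n\cdot n^{j-2})$ triples $(L,O,E)$, and each accounts for at most two faces.

Suppose that $O$ has codimension at least $2$. Then we can choose $d-j-1$ contacts of $\Phi$ whose flats meet in a $(j+1)$-flat $\Pi$, such that $\Pi$ meets the flat of $O$ exactly in $\aff E$. There are $O(n^{d-j-1}\cdot n\cdot n^{j-1})$ triples $(\Pi,O,E)$. In the plane obtained from $\Pi$ by projecting along $E$, the free sides of the codimension-$1$ contacts of $E$ intersect in a convex cone. The face $\Phi$ appears as a ray of this cone. It is a boundary ray, because $\Phi$ has a contact whose flat does not contain $\Pi$. So again each triple accounts for at most two faces.

\paragraph{Regular faces.}
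Each remaining face $\Phi$ is determined by the pair $(v,L)$, and $v$ is the strict minimum of $z$ on $\Gamma$. Choose small disjoint closed balls $N_v$ around the points $v$, such that in a neighborhood of $N_v$ the set $\tau_g-B$ is a halfspace for each codimension-$1$ contact $(f,g)$ of $v$. Choose $x\in\Phi\cap\interior N_v$ lower than all of $\Gamma\cap\partial N_v$. Near $x$, the free space of the $\tau_g$ is the intersection of the free sides of the contacts of $\Phi$.

Shrink each $\tau_g$ slightly about its centroid, and then translate it by a much smaller generic vector. The polytopes $\tau_g-B$ become a transversal family, and their facets move slightly, parallel to themselves. Let $\F'\supseteq\F$ be the new free space. Near $x$, it has a $j$-dimensional face parallel to $L$. This face lies on a set $A$ of $d-j$ facets, whose hyperplanes meet in a flat $L'$ close to $L$.

As the perturbation tends to zero, the set $\F'\cap L'\cap N_v$ accumulates only in $\Gamma$, and it contains a point that tends to $x$. So its lowest point $w$ lies in $\interior N_v$, and is a vertex of $\F'$ on all the facets in $A$. The pair $(w,A)$ determines $v$ and $L$, and hence $\Phi$. Thus the number of regular faces is at most a constant times the number of vertices of $\F'$.

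All but $O(n^{d-1})$ of these vertices are inner, and inner vertices are corners. Finally, replace the simplices by nearby simplices that lie inside them and are in general position. Each corner remains free. A linear function that had a strict local minimum there still attains its minimum over the free part of a small ball in the interior of that ball. So there is a vertex near each corner, and $\F'$ has at most $V(n)$ corners. This proves Lemma \ref{lem_genpos}.

\section{Discussion and open problems}

For a fixed polytopal robot, Theorems \ref{thm_belt}--\ref{thm_lower} determine the dependence on $n$ in every dimension. They say little about the dependence on the robot. In particular, the constant in Theorem \ref{thm_belt} involves the ratio between the longest and the shortest chord of $B$ in an edge direction. Some such dependence is to be expected, since belt polytopes with a bounded number of vertices can approximate a triangle. We do not know its true order.

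We also do not obtain bounds that distinguish the number of convex obstacles from their total complexity, as those of \cite{AS} do in $\R^3$. Our proof of Theorem \ref{thm_patches} uses in several places that each polytope has a bounded number of facets. It would be interesting to remove this restriction for $d\ge4$, and to find an algorithm that constructs $\F$ in time close to its worst-case size.

\end{document}
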